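\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Var}{Var}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{On the collapsing fibers of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Ricci flow that exists for a long time may collapse, and the structure theory of noncollapsed limits then no longer applies. In this article, we determine what a collapsing Ricci flow looks like at a typical point, in all dimensions and without any uniform curvature bound. Outside a set of arbitrarily small measure, every noncollapsed blow-up limit is the static product of a Euclidean space and a compact Ricci-flat space. This describes most of the thin part of an immortal Ricci flow at its collapsing scale. It also shows that compact Ricci-flat fibers are the only obstruction to the boundedness of the entropy of an ancient solution.
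\end{abstract}

\tableofcontents

\section{Introduction}

The study of the Ricci flow divides into a noncollapsed regime and a collapsed one. On a closed manifold and a finite time interval, collapsing is ruled out by Perelman's entropy \cite{Per02}. Bamler \cite{Bam20a,Bam20b,Bam20c} showed that a lower bound for the Nash entropy is already enough for a compactness and partial regularity theory in all dimensions; see \cite{FL25,LW26} for later developments.

On an infinite time interval, the entropy may tend to $-\infty$. An immortal Ricci flow on a closed manifold thus decomposes into a thick part, where the entropy at scale $\sqrt t$ is bounded, and a thin part, where it is not. The thick part is asymptotic to singular Einstein spaces \cite{Bam20c}. The geometry of the thin part is a basic open problem in higher dimensions, and the same problem arises for ancient solutions with unbounded entropy.

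The first question is what the flow collapses along. One expects a compact Ricci-flat fiber, since a small fiber with positive Ricci curvature would quickly disappear and one with negative Ricci curvature would quickly expand. Let us recall the situations in which the fibers are understood.
\begin{enumerate}[(1)]
\item (\cite{CFG92,Lot10}) If the curvature is bounded, for instance on a Type III solution, then the collapse takes place along infranilmanifolds. The limits at the scale of the injectivity radius are flat.
\item (\cite{Per03,Bam18}) In dimension three, the thin part is a graph manifold, and every immortal flow on a closed manifold is of Type III.
\item (\cite{ST12,TZ15}) On a compact K\"ahler manifold with semiample canonical bundle, the K\"ahler-Ricci flow collapses along Calabi-Yau fibers, and its restriction to a smooth fiber converges to a Ricci-flat metric.
\item (\cite{CT06}) Einstein four-manifolds with bounded Euler characteristic collapse with locally bounded curvature away from finitely many points.
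\item (\cite{KW11}) Under a lower Ricci curvature bound, a collapsing sequence can be rescaled so that at most points it converges to the product of a Euclidean space and a nontrivial compact space.
\end{enumerate}
The last result, the Kapovitch-Wilking rescaling theorem, is the closest to ours. It does not apply to a general Ricci flow, which has no lower Ricci curvature bound. We shall prove that the expected picture holds at most points of every Ricci flow.

All Ricci flows in this article are connected and complete, with bounded curvature on compact time intervals. None of our constants depends on these bounds. For a space-time point $z=(x,t)$, we denote by $\nu_{z\,|\,s}$ the conjugate heat kernel measure at time $s<t$, and by $\cN_z(\tau)$ the pointed Nash entropy. The \emph{blow-up at $z$ with scale $r$} is the flow $s\mapsto r^{-2}g_{t+r^2s}$, together with the conjugate heat kernel based at $(x,0)$. The \emph{collapsing scale} of $z$ is
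\[
\rho(z):=\inf\{r>0\,:\,\cN_z(r^2)\le-1\}.
\]
By a \emph{Ricci-flat cylinder} we mean a static metric flow modelled on $\IR^k\times X$, where $0\le k\le n$ and $X$ is a \emph{compact} metric space that is the completion of a Ricci-flat manifold of dimension $n-k$. The singular set is required to have codimension at least four. We call $X$ the \emph{fiber}.

\subsection{Ricci-flat fibers}

Our main result is the following. For a set $E$ in space-time, $E_t$ denotes its slice at time $t$.

\begin{Theorem}[Blow-up limits at typical points]\label{thm:main}
Let $n\ge2$ and $\varepsilon>0$. To every Ricci flow $(M^n,g_t)_{t\in[-3,0]}$ one can assign a Borel set $E=E(\varepsilon)\subset M\times[-1,0]$ in such a way that the following hold.
\begin{enumerate}[(a)]
\item For every $x_0\in M$ we have $\int_{-1}^0\nu_{x_0,0\,|\,t}(E_t)\,dt\le\varepsilon$. If $M$ is closed, then also $\int_{-1}^0|E_t|_{g_t}\,dt\le\varepsilon|M|_{g_{-1}}$.
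\item Let $(M^i,g^i_t)_{t\in[-3,0]}$ be a sequence of $n$-dimensional Ricci flows, with assigned sets $E^i$. Suppose that $z_i\in(M^i\times[-1,0])\setminus E^i$ and $r_i\to0$ satisfy
\[
\inf_i\cN_{z_i}(r_i^2)>-\infty.
\]
Then a subsequence of the blow-ups at $z_i$ with scales $r_i$ $\IF$-converges to a Ricci-flat cylinder.
\end{enumerate}
\end{Theorem}

No assumption is made on the entropy at unit scale. If the flows do collapse, then the fiber is nontrivial.

\begin{Corollary}[Collapsing fibers]\label{cor:fiber}
Let $z_i\in(M^i\times[-1,0])\setminus E^i$ satisfy $\cN_{z_i}(1)\to-\infty$. Then $\rho(z_i)\to0$, and a subsequence of the blow-ups at $z_i$ with scales $\rho(z_i)$ $\IF$-converges to a Ricci-flat cylinder $\IR^k\times X$ with $\dim X\ge1$. If $\dim X\le3$, then $X$ is a closed flat manifold and the convergence is smooth.
\end{Corollary}

Products show that every closed Ricci-flat manifold occurs as a fiber, up to scaling. Products with degenerating K3 surfaces show that singular fibers occur. The exceptional set cannot be removed even for static flows, since collapsing K3 surfaces may develop ALF bubbles \cite{Fos19}.

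It is a short consequence of Bamler's theory that a blow-up limit at points of bounded scalar curvature is Ricci flat. The difficulty in Theorem \ref{thm:main} is to show that the non-Euclidean factor is compact. As in \cite{CC96,KW11}, we use the fact that splitting functions with small Hessian persist at smaller scales. However, the scale $r_i$ may vary arbitrarily from point to point, and between $r_i$ and $1$ no structure theory is available. We therefore introduce a bounded quantity $\Theta^k_\tau$, which measures how far heat flows of Lipschitz functions can have $k+1$ independent gradients at a given point. It is monotone along conjugate heat kernels, and its defects sum over \emph{all} scales to an integrable function. At a typical point, the defect is thus small at most scales. A noncompact factor in the limit would then produce one more splitting function.

The results are local and concern only the scales at which the entropy is bounded. We do not construct a global fibration, and we make no claim about the exceptional set. Parts (a) and (b) of Theorem \ref{thm:main} are proved in Section 3 and Section 4, respectively.

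\subsection{The thin part of an immortal Ricci flow}

For an immortal solution, we obtain the following counterpart of Bamler's description of the thick part.

\begin{Theorem}[The thin part]\label{thm:immortal}
Let $(M^n,g_t)_{t\ge0}$ be a Ricci flow on a closed manifold and let $\varepsilon>0$. For each $T>0$ there is a Borel set $E^T\subset M\times[2T,3T]$ with
\[
\frac1T\int_{2T}^{3T}|E^T_t|_{g_t}\,dt\le\varepsilon|M|_{g_{2T}},
\]
such that the following holds. If $z_i=(x_i,t_i)\in(M\times[2T_i,3T_i])\setminus E^{T_i}$ and $\cN_{z_i}(t_i/2)\to-\infty$, then $\rho(z_i)/\sqrt{t_i}\to0$, and a subsequence of the blow-ups at $z_i$ with scales $\rho(z_i)$ $\IF$-converges to a Ricci-flat cylinder whose fiber has positive dimension.
\end{Theorem}

\subsection{Ancient solutions with unbounded entropy}

An ancient solution has \emph{bounded Nash entropy} if $\inf_{z,\tau}\cN_z(\tau)>-\infty$. This condition yields tangent flows at infinity \cite{Bam20c} and a uniform Sobolev inequality \cite{CMZ23}. Perelman \cite[\S11.1]{Per02} asserted that it is equivalent to $\kappa$-noncollapsing when the curvature operator is nonnegative, and Ma-Zhang \cite{MZ21} proved this. The equivalence is false in general: the product of a shrinking sphere and a Ricci-flat K3 surface is $\kappa$-noncollapsed on all scales and has unbounded entropy. The next theorem shows that every counterexample has a limit of the same kind as this one.

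\begin{Theorem}[The obstruction to bounded entropy]\label{thm:ancient}
For an ancient Ricci flow $(M^n,g_t)_{t\le0}$, the following are equivalent.
\begin{enumerate}[(1)]
\item The Nash entropy is unbounded.
\item There are points $z_i=(x_i,t_i)$ with $t_i\to-\infty$ and $\rho(z_i)<\infty$, such that the blow-ups at $z_i$ with scales $\rho(z_i)$ $\IF$-converge to a Ricci-flat cylinder $\IR^k\times X$ with $\dim X\ge1$.
\end{enumerate}
If the flow is $\kappa$-noncollapsed on all scales in Perelman's sense, then $X$ in (2) is not a smooth flat manifold, and in particular $\dim X\ge4$.
\end{Theorem}

Corollary \ref{cor:fiber}, Theorem \ref{thm:immortal}, and Theorem \ref{thm:ancient} are proved in Section 5.

\section{Ricci-flat \texorpdfstring{$\IF$}{F}-limits}

In this section, we state the results of Bamler that we need and prove two lemmas on heat flows in the limit. For the validity of his results on complete flows with bounded curvature on compact time intervals, see the appendix of \cite{Bam21}.

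\subsection{The heat kernel and the entropy}

Let $\Box=\partial_t-\Delta$. For $z=(x,t)$ and $\tau=t-s>0$, write
\[
d\nu_{z\,|\,s}=K(z\,|\,\cdot,s)\,dg_s=(4\pi\tau)^{-\frac n2}e^{-f}dg_s,\qquad \cN_z(\tau)=\int_M f\,d\nu_{z\,|\,s}-\frac n2.
\]
For a function $F$ on space-time, put $P_\sigma F(z):=\int_M F(\cdot,t-\sigma)\,d\nu_{z\,|\,t-\sigma}$. If $F$ is smooth and both $F$ and $\Box F$ are bounded, then
\begin{equation}\label{eq:duhamel}
F(z)=P_\sigma F(z)+\int_0^\sigma P_s(\Box F)(z)\,ds.
\end{equation}
The \emph{heat flow} of a bounded or Lipschitz function $\phi$ from time $s$ is $u(z)=\int\phi\,d\nu_{z\,|\,s}$. It satisfies $\Box|\nabla u|^2=-2|\nabla^2u|^2$ and $\Box|\nabla u|\le0$, so Lipschitz bounds are preserved. Both $\nabla u$ and $\nabla^2u$ are bounded on compact time intervals after $s$, which justifies our applications of \eqref{eq:duhamel}.

Let $H_n=\frac{(n-1)\pi^2}2+4$ and $\Phi(x)=\int_{-\infty}^x(4\pi)^{-1/2}e^{-y^2/4}dy$. The following facts are contained in \cite[\S3, Theorem 4.1, \S5, Theorem 7.1]{Bam20a}.
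\begin{enumerate}[label=(H\arabic*)]
\item $\Var(\nu_{z\,|\,s}):=\iint d_s^2\,d\nu_{z\,|\,s}\,d\nu_{z\,|\,s}\le H_n(t-s)$.
\item If $u$ is a heat flow from time $s$ with $0<u<1$ after time $s$, then $\Phi^{-1}(u(\cdot,t))$ is $(t-s)^{-1/2}$-Lipschitz.
\item $\cN_z(0+)=0$, and
\[
\frac d{d\tau}\cN_z(\tau)=\int_M(|\nabla f|^2+R)\,d\nu_{z\,|\,t-\tau}-\frac n{2\tau}\le0.
\]
\item If $R\ge0$, $z_j=(x_j,t_j)$, and $s<t^*\le\min\{t_1,t_2\}$, then
\[
\cN_{z_1}(t_1-s)-\cN_{z_2}(t_2-s)\le\sqrt{\frac n{2(t^*-s)}}\;d_{W_1}\big(\nu_{z_1\,|\,t^*},\nu_{z_2\,|\,t^*}\big)+\frac n2\log\frac{t_2-s}{t^*-s}.
\]
\item If $R\ge0$, then $K(z\,|\,\cdot,t-\tau)\le C(n)\tau^{-n/2}e^{-\cN_z(\tau)}$.
\end{enumerate}

\subsection{Noncollapsed limits}

Consider $n$-dimensional Ricci flows $(M^i,g^i_t)_{t\in[-T_i,0]}$ with $T_i\to\infty$, and points $z_i=(x_i,0)$ with $\inf_i\cN_{z_i}(1)>-\infty$. Write $\nu^i_t=\nu_{z_i\,|\,t}$. By \cite{Bam20b}, a subsequence $\IF$-converges on compact time intervals to a metric flow pair $(\cX,(\nu_t)_{t<0})$ with $\Var(\nu_t)\le H_n|t|$. We regard $\cX$ as a flow over $(-\infty,0)$.

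We say that the sequence is \emph{$k$-split} if there are $\varepsilon_i\to0$ and solutions $y^i_1,\dots,y^i_k$ of the heat equation on $M^i\times[-\varepsilon_i^{-1},-\varepsilon_i]$ such that
\[
\int_{M^i}y_a^i\,d\nu^i_t=0,\qquad\int_{-\varepsilon_i^{-1}}^{-\varepsilon_i}\int_{M^i}\big|\langle\nabla y^i_a,\nabla y^i_b\rangle-\delta_{ab}\big|\,d\nu^i_t\,dt\le\varepsilon_i.
\]
These are Bamler's strong splitting maps.

\begin{Theorem}[Bamler]\label{thm:bamler}
The limit has the following properties.
\begin{enumerate}[(1)]
\item \textnormal{(\cite[Theorems 2.4, 2.5]{Bam20c}, \cite[Theorem 9.31]{Bam20b})} The regular part $\cR\subset\cX$ is a smooth Ricci flow space-time. The measures $\nu_t$ and $\nu_{z\,|\,t}$ are concentrated on $\cR_t$, where they have smooth densities solving the conjugate heat equation. The density of $\nu_t$ is positive. There are time-preserving embeddings $\psi_i$ of an exhaustion of $\cR$ into $M^i\times[-T_i,0]$, under which the metrics, the time vector fields, the densities of $\nu^i_t$, and the heat kernels converge locally smoothly.
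\item \textnormal{(\cite[Theorem 2.10, Lemma 15.9]{Bam20c})} The entropies $\cN_{z_i}(\tau)$ converge to the Nash entropy of $\nu_{-\tau}$. The densities in (1) are bounded on compact time intervals before their base times.
\item \textnormal{(\cite[Theorems 2.16, 15.60]{Bam20c})} If $\Ric\equiv0$ on $\cR$, then $\cX=Y\times(-\infty,0)$ is static. Here $(Y,d)$ is a locally compact length space that is the completion of a Ricci-flat manifold $(\cR_Y,g)$, and $\cR=\cR_Y\times(-\infty,0)$ with the standard time vector field. Bounded subsets of $Y$ have finite volume, and the singular set of $Y$ has codimension at least four.
\item \textnormal{(\cite[Theorem 15.50]{Bam20c})} If the sequence is $k$-split, then $\cX=\IR^k\times\cX'$ as a metric flow, and $\cR$ splits accordingly. In particular, the conjugate heat kernels of $\cX$ are products of Euclidean heat kernels and those of $\cX'$.
\item \textnormal{(\cite[Lemma 15.27]{Bam20c})} There are smooth functions $\eta_r:\cR\to[0,1]$ with $|\nabla\eta_r|\le C(n)/r$ and the following property. Let $A>0$ and $P=\{z\in\cX_{[-2,0)}:d_{W_1}(\nu_{z\,|\,-2},\nu_{-2})<A\}$. Then $\{\eta_r>0\}\cap P\cap\cR_t$ is relatively compact in $\cR_t$, and $\{\eta_r<1\}\cap P$ has space-time volume $O(r^3)$ as $r\to0$.
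\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lm:convergence}
Let $s<0$, and let $\phi_i:M^i\to\IR$ be Borel functions that are either uniformly bounded or uniformly Lipschitz with respect to $g^i_s$. Assume that $\phi_i\circ\psi_i\to\phi$ pointwise on $\cR_s$. Then $\int\phi_i\,d\nu^i_s\to\int\phi\,d\nu_s$. Moreover, the heat flows $u_i$ of $\phi_i$ from time $s$ converge locally smoothly on $\cR_{>s}$ to $u(z)=\int\phi\,d\nu_{z\,|\,s}$.
\end{Lemma}

\begin{proof}
Fix $z\in\cR_{>s}$. Compact subsets of $\cR_s$ carry $\nu_{z\,|\,s}$-measure arbitrarily close to $1$, and the heat kernels converge uniformly on them. Hence the distribution of $\phi_i$ under $\nu_{\psi_i(z)\,|\,s}$ converges weakly to that of $\phi$ under $\nu_{z\,|\,s}$. These distributions have uniformly bounded variances, by (H1) in the Lipschitz case. Since they are tight, their second moments are uniformly bounded as well. So their means converge, that is, $u_i(\psi_i(z))\to u(z)$. The same argument applies to $\nu^i_s$.

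The pointwise convergence is locally smooth by interior parabolic estimates. In the bounded case we apply them to $u_i$. In the Lipschitz case we apply them to $du_i$, which is bounded and solves a linear parabolic system.
\end{proof}

\subsection{A displacement estimate}

Next, we show that the conjugate heat kernels of a Ricci-flat limit do not drift. It is essential that the constant below does not depend on the entropy, because our limits are collapsed at large scales.

\begin{Lemma}\label{lm:drift}
Assume that $\Ric\equiv0$ on $\cR$, and let $p\in\cR_Y$. Then
\begin{align}
\int_Yd(p,\cdot)\,d\nu_{p,t\,|\,s}&\le\sqrt{2n(t-s)}&&\text{for all }\ s<t<0,\label{eq:drift1}\\
\int_Yd(p,\cdot)\,d\nu_s&\le\int_Yd(p,\cdot)\,d\nu_{-1}+\sqrt{2n|s|}<\infty&&\text{for all }\ s\le-1.\label{eq:drift2}
\end{align}
\end{Lemma}

\begin{proof}
We first convert the functions $\eta_r$ into time-independent ones, as is done for metric solitons in \cite[Proposition 1.6]{CMZ24}. For $t\in[-2,-1]$, the measure $\nu_t(B(p,1))$ has a positive lower bound and $\Var(\nu_t)\le2H_n$. Thus $\int d(p,\cdot)\,d\nu_t$ is bounded on this interval. By the monotonicity of the $W_1$-distance,
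\[
d_{W_1}(\nu_{x,t\,|\,-2},\nu_{-2})\le d_{W_1}(\delta_x,\nu_t)\le d(x,p)+\int_Yd(p,\cdot)\,d\nu_t.
\]
So, for any $\ell>0$, the set $B(p,2\ell)\times[-2,-1]$ lies in a set $P$ as in Theorem \ref{thm:bamler}(5). Restricting $\eta_r$ to a suitable time slice, we obtain $\eta_r:\cR_Y\to[0,1]$ such that $\{\eta_r>0\}\cap B(p,2\ell)$ is relatively compact in $\cR_Y$ and
\begin{equation}\label{eq:cutoff}
\big|\{\eta_r<1\}\cap B(p,2\ell)\big|=O(r^3),\qquad\int_{\cR_Y\cap B(p,2\ell)}|\nabla\eta_r|^2\,dg=O(r).
\end{equation}

Let $v(\cdot,s)$ be the density of $\nu_{p,t\,|\,s}$, so that $-\partial_sv=\Delta v$ on $\cR_Y$. On compact time intervals, the maximum principle gives $R_{g^i}\ge-o(1)$. Hence (H3) and Fatou's lemma imply
\[
\int_{\cR_Y}\frac{|\nabla v|^2}v(\cdot,s)\,dg\le\frac n{2(t-s)}.
\]
Let $h=(\ell-d(p,\cdot))_+$. The function $h\eta_r$ is Lipschitz and compactly supported in $\cR_Y$. For $s<s'<t$, integration by parts and the Cauchy-Schwarz inequality give
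\[
\left|\int h\eta_r\,\big(v(\cdot,s)-v(\cdot,s')\big)\,dg\right|\le\int_s^{s'}\left(\int|\nabla(h\eta_r)|^2v(\cdot,\sigma)\,dg\right)^{\frac12}\sqrt{\frac n{2(t-\sigma)}}\,d\sigma.
\]
Since $|\nabla h|\le1$ and $v$ is bounded on $[s,s']$, the first factor on the right is at most $1+O(r^{1/2})$ by \eqref{eq:cutoff}. Letting $r\to0$, we obtain
\begin{equation}\label{eq:drift3}
\int\min\{d(p,\cdot),\ell\}\,d\nu_{p,t\,|\,s}\le\int\min\{d(p,\cdot),\ell\}\,d\nu_{p,t\,|\,s'}+\sqrt{2n(t-s)}.
\end{equation}

For $\zeta\in C_c^\infty(\cR_Y)$, formula \eqref{eq:duhamel} on $M^i$ gives $|\zeta(p)-\int\zeta\,d\nu_{p,t\,|\,s'}|\le C(\zeta)(t-s')$ in the limit. So $\nu_{p,t\,|\,s'}\to\delta_p$ weakly as $s'\nearrow t$. Letting $s'\nearrow t$ and then $\ell\to\infty$ in \eqref{eq:drift3} proves \eqref{eq:drift1}. The derivation of \eqref{eq:drift3} applies equally to $\nu_s$, with $t=0$. Taking $s'=-1$ there proves \eqref{eq:drift2}.
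\end{proof}

\section{The exceptional set}

In this section, $(M^n,g_t)_{t\in[-3,0]}$ is an arbitrary Ricci flow. By the maximum principle,
\begin{equation}\label{eq:Rlower}
R\ge-\frac n2\qquad\text{on}\qquad M\times[-2,0].
\end{equation}
We fix two dimensional constants, whose values come from the proof of Proposition \ref{prop:lower}:
\begin{equation}\label{eq:constants}
L:=8\sqrt n,\qquad\alpha:=\tfrac18\,\Phi\Big(\Phi^{-1}\big(\tfrac1{9L}\big)-8L\Big)\in(0,1).
\end{equation}

\subsection{A monotone quantity}

Let $0\le k\le n-1$. A map $U=(u_1,\dots,u_{k+1})$ is called \emph{$k$-admissible from time $s$} if $u_1,\dots,u_k$ are heat flows from time $s$ of $1$-Lipschitz functions, and $u_{k+1}$ is the heat flow from time $s$ of an $\alpha$-Lipschitz function. Let $\lambda_1\ge\dots\ge\lambda_{k+1}\ge0$ be the singular values of the spatial differential $dU$, and put
\[
\Psi(dU):=\sum_{a=1}^{k+1}\big(\lambda_a+\lambda_a^2\big).
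\]
For $z=(x,t)$ and $\tau>0$ with $t-\tau\ge-2$, define
\[
\Theta^k_\tau(z):=\sup\big\{\Psi(dU)(z)\,:\,U\text{ is $k$-admissible from time }t-\tau\big\}.
\]
Since $\sum\lambda_a^2=\sum|\nabla u_a|^2\le k+\alpha^2\le n$, we have $0\le\Theta^k_\tau\le2n$. The definition is invariant under parabolic rescaling.

The function $\Theta^k_\tau(z)$ is lower semicontinuous in $(z,\tau)$, and hence Borel. Indeed, admissible initial data remain admissible at nearby initial times after multiplication by a constant slightly less than $1$, and $dU(z)$ depends continuously on $z$ and on the initial time.

The first lemma says that $\Psi$ detects the rank of $dU$.

\begin{Lemma}\label{lm:rank}
If $U$ is $k$-admissible and $\Psi(dU)(z)\ge2k+3\alpha^2$, then $\lambda_{k+1}(z)\ge\alpha^2$.
\end{Lemma}

\begin{proof}
We have $\sum_{a\le k}\lambda_a\le\sqrt{k(k+\alpha^2)}\le k+\frac12\alpha^2$. Therefore $\Psi(dU)\le2k+\frac32\alpha^2+\lambda_{k+1}$.
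\end{proof}

\begin{Lemma}\label{lm:monotone}
Let $z=(x,t)$, and let $U$ be $k$-admissible from time $t-\tau$. Then
\begin{equation}\label{eq:monotone}
\Psi(dU)(z)+2\int_0^{\tau/2}P_s\big(|\nabla^2U|^2\big)(z)\,ds\le P_{\tau/2}\big(\Psi(dU)\big)(z)\le P_{\tau/2}\Theta^k_{\tau/2}(z).
\end{equation}
\end{Lemma}

\begin{proof}
The second inequality is the definition of $\Theta^k_{\tau/2}$. For the first, we treat the two parts of $\Psi$ separately. The quadratic part satisfies $\Box\sum\lambda_a^2=\Box|dU|^2=-2|\nabla^2U|^2$, and \eqref{eq:duhamel} applies.

For the linear part, let $\beta>0$ and $N_\beta(\xi)=\operatorname{tr}\sqrt{\xi\xi^T+\beta^2I}$ for linear maps $\xi:\IR^n\to\IR^{k+1}$. This is the trace norm of the block matrix $(\xi,\beta I)$, so it is convex. It is also smooth and $O(n)$-invariant. Let $\nabla_t=\partial_t+\Ric$ be the metric-compatible time derivative on $1$-forms. Then $(\nabla_t-\Delta)\,du_a=0$, and consequently
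\[
\Box N_\beta(dU)=-\sum_{j=1}^nD^2N_\beta\big(\nabla_jdU,\nabla_jdU\big)\le0.
\]
Applying \eqref{eq:duhamel} and letting $\beta\to0$, we obtain $\sum\lambda_a(z)\le P_{\tau/2}(\sum\lambda_a)(z)$. Adding the two parts finishes the proof.
\end{proof}

Taking the supremum over $U$ in \eqref{eq:monotone}, we see that the \emph{defect}
\[
\delta^k_\tau:=P_{\tau/2}\Theta^k_{\tau/2}-\Theta^k_\tau
\]
is nonnegative. We define the \emph{total defect} on $M\times[-1,0]$ by
\[
\cD(z):=\sum_{k=0}^{n-1}\int_0^1\delta^k_\tau(z)\,\frac{d\tau}\tau.
\]

\subsection{Proof of the measure estimate}

Let $(\mu_t)_{t\in[-1,0]}$ be either of the families
\begin{equation}\label{eq:families}
\mu_t=\nu_{x_0,0\,|\,t},\qquad\text{or, if $M$ is closed,}\qquad d\mu_t=\frac{e^{-\frac n2(t+1)}}{|M|_{g_{-1}}}\,dg_t.
\end{equation}
In both cases $\mu_t(M)\le1$, and for every bounded Borel function $F\ge0$,
\begin{equation}\label{eq:subinvariant}
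\int_MP_\sigma F(\cdot,t)\,d\mu_t\le\int_MF(\cdot,t-\sigma)\,d\mu_{t-\sigma}\qquad\text{whenever}\qquad-1\le t-\sigma<t\le0.
\end{equation}
For the first family, this is the reproduction formula. For the second, it follows from $\frac d{dt}\int u\,dg_t=-\int Ru\,dg_t\le\frac n2\int u\,dg_t$, which holds for nonnegative heat flows $u$ by \eqref{eq:Rlower}.

\begin{Proposition}\label{prop:total}
We have $\displaystyle\int_{-1}^0\int_M\cD\,d\mu_t\,dt\le3n^2$.
\end{Proposition}

\begin{proof}
Fix $k$ and put $I(\tau):=\int_{-1}^0\int_M\Theta^k_\tau\,d\mu_t\,dt\in[0,2n]$. We estimate the integral of $P_{\tau/2}\Theta^k_{\tau/2}$ by $2n$ for $t<-1+\tau/2$, and by \eqref{eq:subinvariant} for the remaining times. This gives
\[
\int_{-1}^0\int_M\delta^k_\tau\,d\mu_t\,dt\le I(\tau/2)-I(\tau)+n\tau.
\]
The right-hand side telescopes. For $0<a<1$,
\[
\int_a^1\big(I(\tau/2)-I(\tau)+n\tau\big)\frac{d\tau}\tau\le\int_{a/2}^aI(\tau)\frac{d\tau}\tau+n\le2n\log2+n\le3n.
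\]
Since $\delta^k_\tau\ge0$, we may let $a\to0$. Summing over $k$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For a constant $\Lambda=\Lambda(n,\varepsilon)$, define
\begin{equation}\label{eq:E}
E:=\big\{z\in M\times[-1,0]\,:\,R(z)>\Lambda\ \text{ or }\ \cD(z)>\Lambda\big\}.
\end{equation}
By Proposition \ref{prop:total}, the set $\{\cD>\Lambda\}$ has $d\mu_t\,dt$-measure at most $3n^2/\Lambda$.

For the first family in \eqref{eq:families}, (H3) gives $\int(R+\frac n2)\,d\mu_t\le n/|t|$. In view of \eqref{eq:Rlower},
\[
\int_{-1}^0\mu_t(\{R>\Lambda\})\,dt\le\int_{-1}^0\min\Big\{1,\frac n{\Lambda|t|}\Big\}\,dt\le2\sqrt{\frac n\Lambda}.
\]
For the second family, we have $\int(R+\frac n2)\,d\mu_t=-\frac d{dt}\mu_t(M)$, so the same quantity is at most $1/\Lambda$. Both estimates in (a) follow if $\Lambda$ is large enough.
\end{proof}

\section{Compactness of the fiber}

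We now prove Theorem \ref{thm:main}(b). Throughout this section, $(M^i,g^i_t)_{t\in[-r_i^{-2},0]}$ denotes the blow-up at $z_i$ with scale $r_i$, and we use the notation of Subsection 2.2. By \eqref{eq:Rlower}, \eqref{eq:E}, and scale invariance,
\begin{equation}\label{eq:rescaled}
R_{g^i}\ge-\frac n2r_i^2,\qquad R_{g^i}(z_i)\le\Lambda r_i^2,\qquad\sum_{k=0}^{n-1}\int_0^{r_i^{-2}}\delta^k_\tau(z_i)\,\frac{d\tau}\tau\le\Lambda.
\end{equation}

\subsection{The limit is a static product}

Pass to an $\IF$-convergent subsequence. Since $\Box R=2|\Ric|^2$, formulas \eqref{eq:duhamel} and \eqref{eq:rescaled} give
\[
2\int_{-r_i^{-2}}^0\int_{M^i}|\Ric|^2\,d\nu^i_t\,dt\le\Big(\Lambda+\frac n2\Big)r_i^2\longrightarrow0.
\]
By Theorem \ref{thm:bamler}(1), we have $\Ric\equiv0$ on $\cR$. So the limit is static, modelled on a space $Y$.

Let $k\in\{0,\dots,n\}$ be the largest integer for which some subsequence is $k$-split, and pass to such a subsequence. Then $\cX=\IR^k\times\cX'$. The Euclidean coordinates $y_1,\dots,y_k$ solve the heat equation on $\cR$ and have vanishing Hessians, so they are independent of time. The splitting is therefore the same on each time slice, and we may write
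\[
Y=\IR^k\times X.
\]
Here $X$ is a complete, locally compact length space. By the Hopf-Rinow theorem, it remains only to show that $X$ is bounded. If $k=n$, then $X$ is a point, so we assume $k\le n-1$.

\subsection{An unbounded factor produces a new direction}

\begin{Proposition}\label{prop:lower}
If $X$ is unbounded, then for every sufficiently large $\tau$ we have
\[
\liminf_{i\to\infty}P_{\tau/2}\Theta^k_{\tau/2}(z_i)\ge2k+4\alpha^2.
\]
\end{Proposition}

\begin{proof}
Fix $p\in\cR_Y$, and let $\pi:Y\to X$ be the projection. By \eqref{eq:drift2}, we have $\int d(p,\cdot)\,d\nu_{-\tau/4}\le\sqrt{n\tau}$ for all large $\tau$. Fix such a $\tau$, and rescale the sequence and its limit so that $\tau=1$. Recalling that $L=8\sqrt n$, we obtain
\begin{equation}\label{eq:mass}
\nu_{-1/4}\big(B(p,L)\big)\ge\tfrac78.
\end{equation}
For a Borel set $\Omega\subset Y$, let $v_i^\Omega$ be the heat flow on $M^i$, from time $-2$, of the indicator function of $\psi_i(\Omega\times\{-2\})$. Here $\psi_i$ is applied to the part of the set on which it is defined. By Lemma \ref{lm:convergence}, $v_i^\Omega$ converges locally smoothly on $\cR_{>-2}$ to $v^\Omega(z)=\nu_{z\,|\,-2}(\Omega)$. For the sets $\Omega$ below, $0<v_i^\Omega<1$ after time $-2$ when $i$ is large.

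\medskip
\noindent\textbf{Step 1.} \emph{The first $k$ functions.}
Let $\Omega_a=\{y_a>0\}$ for $1\le a\le k$. Since the conjugate heat kernels of $\cX$ are products, $v^{\Omega_a}(\cdot,-1)=\Phi(y_a)$. The functions $\Phi^{-1}(v_i^{\Omega_a}(\cdot,-1))$ therefore converge to $y_a$, and they are $1$-Lipschitz on all of $M^i$ by (H2). Let $u_{i,a}$ be their heat flows from time $-1$. By Lemma \ref{lm:convergence},
\begin{equation}\label{eq:first-k}
u_{i,a}\longrightarrow y_a\qquad\text{locally smoothly on }\cR_{>-1}.
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{The last function.}
Let $\Omega=\IR^k\times B_X(\pi(p),L)$, and write $v_i=v_i^\Omega$ and $v=v^\Omega$. By (H2), we have $|\nabla v_i|\le(4\pi)^{-1/2}<1$ for $t\ge-1$. The function $v$ is constant along the Euclidean factor. We claim that
\begin{equation}\label{eq:gradient-lower}
\int_{\cR_Y}|\nabla v|(\cdot,-\tfrac12)\,d\nu_{-1/2}\ge4\alpha.
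\end{equation}

Since $X$ is an unbounded length space and $\cR_Y$ is dense, there is $q\in\cR_Y$ with $d(p,q)<3L$ and $d_X(\pi(p),\pi(q))>2L$. Then $B(p,L)\subset\Omega$ and $B(q,L)\cap\Omega=\emptyset$. For $t=-\frac14$ and $s=-2$, the right-hand side of \eqref{eq:drift1} is at most $L/4$. Markov's inequality gives
\[
v(p,-\tfrac14)\ge\tfrac34,\qquad v(q,-\tfrac14)\le\tfrac14.
\]
Let $p_i,q_i\in M^i$ correspond to $(p,-\frac14)$ and $(q,-\frac14)$ under $\psi_i$. The distance $d$ is the length metric of $\cR_Y$. So local smooth convergence and \eqref{eq:mass} imply that, at time $-\frac14$ and for large $i$,
\[
d(p_i,q_i)\le3L,\qquad v_i(p_i)-v_i(q_i)\ge\tfrac13,\qquad\nu^i_{-1/4}\big(B(p_i,L)\big)\ge\tfrac12.
\]
In particular, there is a point $o_i$ with $d(o_i,p_i)\le3L$ and $|\nabla v_i|(o_i,-\frac14)\ge\frac1{9L}$.

Let $w_i$ be the heat flow of $|\nabla v_i|(\cdot,-\frac12)$ from time $-\frac12$. Since $\Box|\nabla v_i|\le0$, we have $w_i(o_i,-\frac14)\ge\frac1{9L}$. Also $0<w_i<1$ after time $-\frac12$, so $\Phi^{-1}(w_i(\cdot,-\frac14))$ is $2$-Lipschitz by (H2). Every point of $B(p_i,L)$ lies within distance $4L$ of $o_i$. By \eqref{eq:constants}, we get $w_i(\cdot,-\frac14)\ge8\alpha$ on $B(p_i,L)$. The reproduction formula now yields
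\[
\int_{M^i}|\nabla v_i|(\cdot,-\tfrac12)\,d\nu^i_{-1/2}=\int_{M^i}w_i(\cdot,-\tfrac14)\,d\nu^i_{-1/4}\ge4\alpha.
\]
The integrands on the left are uniformly bounded, so \eqref{eq:gradient-lower} follows from Lemma \ref{lm:convergence}.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}
The map $U_i=(u_{i,1},\dots,u_{i,k},\alpha v_i)$ is $k$-admissible from time $-1$. By \eqref{eq:first-k}, $dU_i$ converges on $\cR_{-1/2}$ to $(dy_1,\dots,dy_k,\alpha\,dv)$. These covectors are mutually orthogonal, so the limiting singular values are $1,\dots,1,\alpha|\nabla v|$. By the definition of $\Theta^k_{1/2}$, Lemma \ref{lm:convergence}, and \eqref{eq:gradient-lower},
\[
\liminf_{i\to\infty}P_{1/2}\Theta^k_{1/2}(z_i)\ge\lim_{i\to\infty}\int_{M^i}\Psi(dU_i)\,d\nu^i_{-1/2}\ge2k+\alpha\int_{\cR_Y}|\nabla v|\,d\nu_{-1/2}\ge2k+4\alpha^2.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

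Proposition \ref{prop:lower} gives a new direction on average at large scales. The smallness of the defect carries it to the point $z_i$ itself, and hence to every smaller scale.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Suppose that $X$ is unbounded. By \eqref{eq:rescaled} and Fatou's lemma,
\[
\int_0^\infty\liminf_{i\to\infty}\delta^k_\tau(z_i)\,\frac{d\tau}\tau\le\Lambda.
\]
So there are scales $\tau_m\to\infty$ with $\liminf_i\delta^k_{\tau_m}(z_i)<1/m$. In view of Proposition \ref{prop:lower}, we can choose a subsequence, indexed by $m$, such that $\tau_m\le r_m^{-2}$ and
\[
\delta^k_{\tau_m}(z_m)<\frac1m,\qquad P_{\tau_m/2}\Theta^k_{\tau_m/2}(z_m)>2k+4\alpha^2-\frac1m.
\]
Let $U_m$ be $k$-admissible from time $-\tau_m$, with $\Psi(dU_m)(z_m)>\Theta^k_{\tau_m}(z_m)-1/m$. Then $\Psi(dU_m)(z_m)>2k+4\alpha^2-3/m$. By Lemma \ref{lm:rank}, the Gram matrix $G_m=dU_m\,dU_m^T(z_m)$ satisfies $G_m\ge\alpha^4I$ for large $m$. By Lemma \ref{lm:monotone},
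\[
\int_{-\tau_m/2}^0\int_{M^m}|\nabla^2U_m|^2\,d\nu^m_t\,dt\le\frac1m.
\]

Define $y^m:=G_m^{-1/2}\big(U_m-U_m(z_m)\big)$. Its $k+1$ components solve the heat equation and vanish at $z_m$, so they have zero mean with respect to each $\nu^m_t$. With $C=C(n)$, we have
\[
|\nabla y^m|\le C,\qquad\int_{-\tau_m/2}^0\int_{M^m}|\nabla^2y^m|^2\,d\nu^m_t\,dt\le\frac Cm.
\]
The function $e=\langle\nabla y^m_a,\nabla y^m_b\rangle-\delta_{ab}$ vanishes at $z_m$. It satisfies $|e|\le C$, $|\nabla e|\le C|\nabla^2y^m|$, and $\Box e=-2\langle\nabla^2y^m_a,\nabla^2y^m_b\rangle$. Therefore
\[
|\Box e^2|=\big|2e\,\Box e-2|\nabla e|^2\big|\le C|\nabla^2y^m|^2,
\]
and \eqref{eq:duhamel} gives
\[
\int_{M^m}e^2\,d\nu^m_t\le\frac Cm\qquad\text{for all}\qquad t\in[-\tau_m/2,0).
\]
Hence the subsequence is $(k+1)$-split, with $\varepsilon_m=\max\{2/\tau_m,(C/m)^{1/4}\}$. This contradicts the maximality of $k$. So $X$ is compact, and the limit is a Ricci-flat cylinder.
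\end{proof}

\section{Immortal and ancient solutions}

\subsection{The collapsing scale}

\begin{proof}[Proof of Corollary \ref{cor:fiber}]
Let $\rho_i=\rho(z_i)$. For large $i$, we have $0<\rho_i<1$ and $\cN_{z_i}(\rho_i^2)=-1$. By (H3) and \eqref{eq:Rlower},
\begin{equation}\label{eq:entropy-derivative}
\frac d{d\tau}\cN_{x,t}(\tau)\ge-\frac n2-\frac n{2\tau}\qquad\text{as long as}\qquad t-\tau\ge-2.
\end{equation}
Integrating, we obtain $\cN_{z_i}(1)\ge-1-\frac n2+n\log\rho_i$. Thus $\rho_i\to0$, and Theorem \ref{thm:main}(b) yields a limit $\IR^k\times X$.

Suppose that $k=n$. Then $\nu_t$ is a conjugate heat flow on $\IR^n$ whose variance tends to zero as $t\nearrow0$. It is therefore a Euclidean heat kernel, and its Nash entropy vanishes. But by Theorem \ref{thm:bamler}(2), its entropy at scale $1$ equals $-1$. Hence $\dim X\ge1$.

The singular set of $\IR^k\times X$ is invariant under translations of $\IR^k$ and has dimension at most $n-4$. If $\dim X\le3$, it must be empty. Then $X$ is a closed Ricci-flat manifold of dimension at most three, so it is flat. The convergence is smooth by Theorem \ref{thm:bamler}(1).
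\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:immortal}]
Apply Theorem \ref{thm:main} to the flow $T^{-1}g_{(3+t)T}$, $t\in[-3,0]$, and let $E^T$ be the corresponding subset of $M\times[2T,3T]$. The volume estimate is Theorem \ref{thm:main}(a). Since $T_i\le t_i/2\le3T_i/2$, inequality \eqref{eq:entropy-derivative} for the rescaled flow gives
\[
\cN_{z_i}(T_i)\le\cN_{z_i}(t_i/2)+C(n)\longrightarrow-\infty.
\]
The conclusion follows from Corollary \ref{cor:fiber}.
\end{proof}

\subsection{Proof of the entropy criterion}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
On an ancient solution we have $R\ge0$. Letting $s\to-\infty$ in (H4) shows that $\lim_{\tau\to\infty}\cN_z(\tau)$ does not depend on $z$. By (H3), this limit equals $\inf_{z,\tau}\cN_z(\tau)$.

Assume (1). Fix $x_0\in M$, let $\tau_i\to\infty$, and consider the flows $g^i_t=\tau_i^{-1}g_{\tau_it}$ on $[-3,0]$. Their entropies satisfy $\cN^i_{x_0,0}(1)\to-\infty$. Let $\mu^i_t$ be the conjugate heat kernel of $g^i$ based at $(x_0,0)$. By (H1) and Markov's inequality, the set
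\[
\Big\{(x,t)\in M\times[-1,-\tfrac12]\,:\,d_{W_1}(\delta_x,\mu^i_t)\le2\sqrt{H_n}\Big\}
\]
has $d\mu^i_t\,dt$-measure at least $\frac14$. By Theorem \ref{thm:main}(a) with $\varepsilon=\frac18$, it contains a point $z_i=(x_i,s_i)\notin E^i$. Applying (H4) with $t^*=s_i$ and $s=s_i-1$, and then (H3), we get
\[
\cN^i_{z_i}(1)\le\cN^i_{x_0,0}(1-s_i)+C(n)\le\cN^i_{x_0,0}(1)+C(n)\longrightarrow-\infty.
\]
In the original flow, these points lie at times $\tau_is_i\to-\infty$. Now (2) follows from Corollary \ref{cor:fiber}.

Conversely, assume (2), and suppose that the entropy is bounded. By (H5) and local smooth convergence, the density of $\nu_{-\tau}$ in the limit is at most $C\tau^{-n/2}$ for all $\tau>0$, with $C$ independent of $\tau$. Since $\Var(\nu_{-\tau})\le H_n\tau$, some ball of radius $2\sqrt{H_n\tau}$ in $\IR^k\times X$ has $\nu_{-\tau}$-measure at least $\frac12$. Its volume is at most $C(n)|X|\tau^{k/2}$. Hence $\frac12\le C'\tau^{(k-n)/2}$ for all $\tau$, which is impossible for $k<n$. This proves (1).

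Finally, suppose that $X$ in (2) is a smooth flat manifold. Then the convergence is smooth on compact subsets of $\IR^k\times X\times(-\infty,0)$. For each $r>0$ and large $i$, the blow-ups contain a ball of radius $r$ at time $-1$ on which $|\Rm|\le r^{-2}$ throughout $[-1-r^2,-1]$, and whose volume is at most $C(n)|X|r^k$. Since $k<n$ and $r$ is arbitrary, the flow is not $\kappa$-noncollapsed on all scales for any $\kappa>0$. Fibers of dimension at most three are smooth and flat, as shown in the proof of Corollary \ref{cor:fiber}, so the last assertion follows.
\end{proof}

\end{document}
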